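\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\def\D{\mathrm{D}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\A{\mathscr{A}}
\def\B{\mathscr{B}}
\def\K{\mathscr{K}}
\def\N{\mathscr{N}}
\def\P{\mathscr{T}}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}

\begin{document}

\title[Nonintegrability for Every Small Parameter Value]
{Nonintegrability of Nearly Integrable Hamiltonian Systems for Every Small Value of the Parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Poincar\'e's theorem excludes additional first integrals of a nearly integrable Hamiltonian system only when they depend analytically on the small parameter. We remove this restriction for three or more degrees of freedom. Suppose that the unperturbed Hamiltonian is nondegenerate and that the directions of the nonvanishing resonant harmonics are somewhere dense. Then, for every sufficiently small $\epsilon\neq0$, no first integral independent of the energy is holomorphic on a prescribed, arbitrarily thin, complex neighborhood of the phase space. If one resonant potential has nondegenerate extrema, then for every such $\epsilon$ the system is also not real-analytically integrable in the sense of Liouville or Bogoyavlenskij. There are no exceptional values of $\epsilon$, and no convexity is assumed. An example shows that the first statement is false for two degrees of freedom.
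\end{abstract}
\maketitle

\section{Introduction}

The problem that Poincar\'e \cite{P90,P92} placed at the center of dynamics concerns the systems
\begin{equation}\label{sys}
\dot I=-\partial_\theta H_\epsilon,\quad \dot\theta=\partial_IH_\epsilon,\qquad
H_\epsilon=h(I)+\epsilon f(I,\theta;\epsilon),\quad (I,\theta)\in U\times\T^n,
\end{equation}
where $U\subset\R^n$ is a domain, $\T^n=\R^n/2\pi\Z^n$, and $h,f$ are real-analytic. Let $\omega=\D h$ and let $\hat f_m(I)$, $m\in\Z^n$, be the Fourier coefficients of $f(I,\theta;0)$. For a primitive vector $k\in\Z^n$ put
\[
R_k=\{I\in U\mid k\cdot\omega(I)=0\},\qquad V_k(I,q)=\sum_{j\in\Z}\hat f_{jk}(I)e^{ijq}.
\]
We call $k$ \emph{active} if $V_k(I,\cdot)$ is nonconstant for some $I\in R_k$. In its most familiar form, his nonintegrability theorem reads as follows (see Chapter~V of \cite{P92} and Chapter~IV of \cite{K96}).

\begin{thm}[Poincar\'e]\label{thm:P}
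Suppose that $\omega$ maps $U$ diffeomorphically onto a ball and that every primitive $k$ with $R_k\ne\emptyset$ is active. Then every first integral of \eqref{sys} that is analytic in $(I,\theta,\epsilon)$ near $\epsilon=0$ is functionally dependent on $H_\epsilon$.
\end{thm}

Kozlov \cite{K83,K96} extended this to non-Hamiltonian systems. Motonaga and Yagasaki \cite{MY} obtained a version for integrability in the sense of Bogoyavlenskij \cite{B98} and related it to the Melnikov methods. Further versions are given in \cite{Y,GM,ZMEV}. All of these results expand the integrals in powers of $\epsilon$, so they say nothing about any single system of the family. Whether the conclusion survives when $\epsilon\neq0$ is fixed is an old question (cf.\ \cite{K83,K96}). The difficulty is that the argument needs infinitely many resonances, while each resonance is under control only for $|\epsilon|$ below its own threshold.

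Two lines of work come closest to this question. Arnaud, Massetti and Sorrentino \cite{AMS} and Fierobe and Sorrentino \cite{FS} showed that, in analytic families of twist maps, a given periodic torus exists either for all parameter values or for a discrete set of them. Arguments of this type leave exceptional parameter values. Gulkanov's preprint \cite{G} obtains Arnold diffusion for all small $\epsilon$, but for a residual set of perturbations that is not described by conditions on the Fourier coefficients.

In this paper we treat \emph{every} small $\epsilon\ne0$ when $n\ge3$, under a hypothesis weaker than that of Theorem~\ref{thm:P}. We exclude all additional first integrals that are holomorphic on a fixed complex neighborhood of the phase space. Under a mild extra condition we also exclude real-analytic integrability.

The proof uses only finitely many resonances. Near a resonance $k$ we construct complex invariant tori with one imaginary frequency, similar to the instantons of tunneling theory. They meet the real phase space, and a first integral is constant on them. Where a second active resonance $l$ crosses $R_k$ obliquely, the real dynamics does not preserve this family of tori. This forces one linear relation on the frequency vector of the flow generated by the integral. A single crossing cannot supply all the relations needed, because an adiabatic invariant survives there up to exponentially small errors. We therefore transport the relations along $R_k$, using the quasi-analytic dependence of real KAM tori on their frequencies.

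Several ingredients are not new. Quasi-analyticity was suggested by Kolmogorov and established in \cite{CMS,T}. The continuation of periodic circles in Lemma~\ref{lem:defect} adapts \cite{AMS,FS}. Non-orthogonal harmonics were identified as an obstruction to integrability by Kozlov and Treshchev \cite{KT}.

The paper is organized as follows. Section~2 states the main theorems and Section~3 proves them. Section~4 relates them to the Melnikov method, and Section~5 gives three examples. The KAM theorem that we use is proved in Appendix~A.

\section{Main Results}

Let $\K$ be the set of active vectors. We make the following assumptions.
\begin{enumerate}
\item[\bf(A1)] $\omega$ is a diffeomorphism of $U$ onto an open ball.
\item[\bf(A2)] The set $\{k/|k|\mid k\in\K\}$ is dense in some nonempty open subset $O$ of the unit sphere.
\end{enumerate}
Assumption (A1) is the local form of $\det\D^2h\neq0$. Assumption (A2) holds under the hypotheses of Theorem~\ref{thm:P}, but it also allows arbitrarily sparse spectra. Our first main result is the following.

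\begin{thm}\label{thm:1}
Let $n\ge3$ and suppose that (A1) and (A2) hold. For every complex neighborhood $\mathscr W$ of $U\times\T^n$ there is $\epsilon_0>0$ with the following property. If $0<|\epsilon|<\epsilon_0$, then every first integral $F$ of \eqref{sys} that is holomorphic on $\mathscr W$ satisfies $dF\wedge dH_\epsilon\equiv0$ on $U\times\T^n$.
\end{thm}

We next consider integrals that are only real-analytic. Following \cite{B98}, we call \eqref{sys} \emph{real-analytically integrable} if, for some $j\ge1$, it has $j$ commuting analytic vector fields, including its own, and $2n-j$ common analytic first integrals, both families being independent almost everywhere. Liouville integrability is a special case. We need one more assumption.
\begin{enumerate}
\item[\bf(A3)] There are $k\in\K$ with $k/|k|\in O$ and $I_0\in R_k$ such that $k\cdot\D^2h(I_0)k\ne0$, and $\partial_q^2V_k(I_0,q)\neq0$ wherever $V_k(I_0,\cdot)$ attains its maximum or its minimum.
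\end{enumerate}

\begin{thm}\label{thm:2}
Let $n\ge3$ and suppose that (A1)--(A3) hold. There is $\epsilon_0>0$ such that, for $0<|\epsilon|<\epsilon_0$, any $n$ real-analytic first integrals of \eqref{sys} on $U\times\T^n$ are functionally dependent, and \eqref{sys} is not real-analytically integrable.
\end{thm}

\begin{rmk}\
\begin{enumerate}
\item[(i)] Theorem~\ref{thm:1} contains Theorem~\ref{thm:P} for $n\ge3$. Indeed, after $U$ is shrunk, a function analytic in $(I,\theta,\epsilon)$ is holomorphic on a fixed $\mathscr W$. We require no bound on $F$ and no relation between different values of $\epsilon$.
\item[(ii)] Theorem~\ref{thm:1} is false for $n=2$; see Section~5.3.
\item[(iii)] We do not exclude a single additional integral that is merely real-analytic, with a complex domain shrinking as $\epsilon\to0$. Nor do we treat every perturbation whose Poincar\'e set, in the sense of \cite{K96}, is dense.
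\end{enumerate}
\end{rmk}

\section{Proofs of the Main Theorems}

We write $\xi=(\xi_1,\xi')$ for vectors, $X_F$ for the Hamiltonian vector field of $F$, and $\T^n_s=\{|\Im\phi|<s\}$. The \emph{spectrum} of a function is the set of its nonzero Fourier modes.

\subsection{Invariant tori with complex frequencies}

Let $\Xi\subset\C^n$ be bounded and open, and let $\Xi_s$ be its $s$-neighborhood. Consider
\[
H=\omega_*\cdot\xi+N(\xi)+P(\xi,\phi),\qquad\omega_*\in\R^n,
\]
with $N,P$ holomorphic and bounded on $\Xi_s\times\T_s^n$, in one of two cases.
\begin{enumerate}
\item[(a)] $\D^2N$ is invertible on $\overline\Xi$. We put $\Omega(\xi)=\{\omega_*+\D N(\xi)\}$.
\item[(b)] $N=N_1(\xi_1)+\frac12\xi'\cdot A'\xi'$ with $\det A'\ne0$, and $\omega_{*1}=0$. On $\overline\Xi$ the derivative $dN_1/d\xi_1$ takes values in an open disc $\mathbb D$ with $\overline{\mathbb D}\cap\R=\emptyset$. We put $\Omega(\xi)=\mathbb D\times\{\omega_*'+A'\xi'\}$.
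\end{enumerate}
For a subgroup $\Lambda\subset\Z^n$ let
\[
\Xi_\gamma^\Lambda=\{\xi\in\Xi\mid |m\cdot\omega|\ge\gamma|m|^{-n}\text{ for all }m\in\Lambda\setminus\{0\},\ \omega\in\Omega(\xi)\},
\qquad\Xi_\gamma=\Xi_\gamma^{\Z^n}.
\]

\begin{prop}\label{prop:KAM}
For each small $\gamma>0$ there is $\delta>0$, independent of $\omega_*$ and $\Lambda$, with the following property. Let $|P|\le2\delta$ and let the spectrum of $P$ lie in $\Lambda$. For $\xi\in\Xi_\gamma^\Lambda$ there is an invariant Lagrangian torus
\[
X_\xi(\phi)=(\xi,\phi)+W_\xi(\phi),\qquad\phi\in\T^n_{s/2},
\]
on which $\dot\phi=\omega_\xi\in\Omega(\xi)$. Moreover:
\begin{enumerate}
\item[(i)] $|W_\xi|\le\gamma$ and $|W_\xi-W_{\tilde\xi}|\le\gamma|\xi-\tilde\xi|$. The map $W$ is holomorphic in $\phi$ and along every holomorphic family of pairs $(\xi,P)$ satisfying the hypotheses.
\item[(ii)] $W_\xi$ has spectrum in $\Lambda$ and depends on $\omega_*$ only through $m\cdot\omega_*$, $m\in\Lambda$. For $\xi\in\Xi_\gamma$ it is unchanged if $\Lambda$ is replaced by $\Z^n$.
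\item[(iii)] Let $\iota$ be complex conjugation, possibly composed with the change of sign of the first component. If $H(\iota\xi,\iota\phi)=\overline{H(\xi,\phi)}$ and $\iota\xi=\xi$, then $X_\xi(\iota\phi)=(\iota\times\iota)X_\xi(\phi)$.
\item[(iv)] In case (a) there are symplectic coordinates $(\eta,\phi)$ in which the torus is $\eta=0$ and $H=\mathrm{const}+\omega_\xi\cdot\eta+\frac12\eta\cdot C(\phi)\eta+O(|\eta|^3)$, where the mean of $C$ is invertible. In case (b), $|\omega_{\xi,1}-dN_1/d\xi_1|\le\gamma$, and the action integral along each $\phi_1$-loop equals $2\pi\xi_1$.
\end{enumerate}
\end{prop}

We use the following consequence twice. Suppose that $H$ has the symmetry in (iii), and that $\iota$ changes the sign exactly in case (b). Among the parameters with $\iota\xi=\xi$, those outside $\Xi_\gamma$ have measure $O(\gamma)$, uniformly in $\omega_*$. In case (b) this holds because $\omega_\xi'$ is real, so that only $m_1=0$ imposes a condition. By (i) and Lipschitz extension, the real points of the tori fill the corresponding real region, away from its boundary, up to measure $O(\gamma)$.

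\subsection{The resonant pendulum}

We first choose $k\in\K$ with $k/|k|\in O$ and $I_0\in R_k$ such that
\begin{equation}\label{base}
k\cdot\D^2h(I_0)k\neq0,\quad V_k(I_0,\cdot)\not\equiv\mathrm{const},\quad m\cdot\omega(I_0)\ne0\ \text{ for } m\in\Z^n\setminus\Z k.
\end{equation}
By (A2) there is $I$ with $\omega(I)\neq0$ such that the hyperplane $\omega(I)^\perp$ meets $O$. Since $n\ge3$, the nondegenerate form $\D^2h(I)$ does not vanish identically on this hyperplane. It is therefore nonzero at some vector of $O\cap\omega(I)^\perp$. Take $k\in\K$ with direction close to that vector. Then almost every point of $R_k$ near $I$ satisfies \eqref{base}. For Theorem~\ref{thm:2} we take $k$ from (A3) and move $I_0$ slightly along $R_k$.

After a unimodular change of the angles, $k=(1,0,\dots,0)$ and $\theta=(q,\theta')$. Put $A=\D^2h(I_0)$, $a=A_{11}$ and $V=V_k(I_0,\cdot)$. Changing the signs of $H_\epsilon$ and $\epsilon$ and adding a constant to $f$, we may assume $a>0$, $\epsilon>0$ and $\max V=0$. For $\mu\in[0,1]$ let
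\begin{equation}\label{model}
K_\mu=\tfrac12p\cdot Ap+\mu V(q)=e+\tfrac12p'\cdot A'p',\qquad e=\tfrac a2y^2+\mu V(q),\quad y=p_1+\alpha\cdot p'.
\end{equation}
Here $\alpha\in\R^{n-1}$, and $A'$ is an invertible Schur complement of $A$.

\begin{lem}\label{lem:inst}
For every $\sigma>0$ there are a disc $\Xi_1\subset\C$ centered on $i\R$, a number $s>0$, and a holomorphic symplectic immersion $(\xi_1,\phi_1)\mapsto(y,q)$ of $(\Xi_1)_s\times\T^1_s$ into $\{|\Im q|<\sigma\}$ with the following properties.
\begin{enumerate}
\item[(i)] $\frac a2y^2+V(q)=N_1(\xi_1)$, where $N_1$ is as in case (b).
\item[(ii)] Complex conjugation corresponds to $(\xi_1,\phi_1)\mapsto(-\bar\xi_1,-\bar\phi_1)$.
\item[(iii)] For some $\xi_1^0\in\Xi_1\cap i\R$, the image $(y_0,q_0)$ of $(\xi_1^0,0)$ has $y_0>0$ and energy $e_0>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Near a maximum point $q_*$ we have $V=-c(q-q_*)^b(1+O(q-q_*))$ with $b$ even. On the energy level $c\kappa^b$ put $q=q_*+\kappa w$ and rescale time. This gives
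\[
\dot w^2=1+w^b+O(\kappa),\qquad w(0)=0,\quad\dot w(0)=1.
\]
For $\kappa=0$, the Schwarz--Christoffel integral $t(w)=\int_0^w(1+w^b)^{-1/2}dw$ maps the sector $0<\arg w<\pi/b$ onto a triangle with vertices $0$, $t_*=t(e^{i\pi/b})$ and $t(\infty)>0$. The angle at $t_*$ is right, and the triangle is a half-strip when $b=2$. The altitude from $t_*$ avoids $t(\infty)$. Hence $w(t)$ is holomorphic along $[0,\Re t_*]$ and along this altitude, and $\dot w$ has a simple zero at $t_*$.

These facts persist for small $\kappa>0$, with $t_*$ slightly moved. The solution is even about $t_*$. Since it is real on $\R$, it is also even about $\bar t_*$. It therefore continues periodically along the line $\Re t=\Re t_*$, on which $q-q_*=O(\kappa)$. Fix $\kappa$ small, and let $(y_0,q_0)$ be the real point on this line.

For $e$ near $e_0$, the solution that starts at $q=q_0$ with energy $e$ is periodic near the imaginary time axis. Its period $iT_*(e)$ is holomorphic, and $T_*$ is real for real $e$. The required variables are given by $t=iT_*(e)\phi_1/2\pi$ and $\xi_1=(i/2\pi)\int_{e_0}^eT_*$.
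\end{proof}

Under (A3) we make a specific choice instead. There are real-analytic symplectic coordinates $(w_-,w_+)$ near the saddle in which the pendulum energy is a function $e(w_+w_-)$ with $e'(0)>0$ \cite{M58}. For a small $w_0>0$ we put
\begin{equation}\label{moser}
w_+=w_0e^{i\phi_1},\qquad w_-=\zeta/w_+,\qquad\xi_1=i\zeta .
\end{equation}
We take a small disc $\Xi_1$ centered at $0$ and a point $\xi_1^0=i\zeta_0$ with $\zeta_0>0$. Changing the signs of $w_\pm$ if necessary, we have $y_0>0$.

For $e>0$ the pendulum rotates with period $T(e,\mu)=\int_0^{2\pi}(2a(e-\mu V))^{-1/2}dq$, and $\partial_eT<0$. Let $u=(L,u')$ with $|u'|=1$. During one turn with $y>0$, the quantity $u'\cdot\theta'$ increases by $2\pi u'\cdot\alpha+T\,u'\cdot A'p'$. Put
\[
\beta(\mu)=-\frac{2\pi(L+u'\cdot\alpha)}{T(e_0,\mu)},\quad p'(\mu)=\beta(\mu)A'^{-1}u',\quad E(\mu)=e_0+\tfrac12p'(\mu)\cdot A'p'(\mu).
\]
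Let $\tau_\mu(z)$ be that increase when $K_\mu=E(\mu)$ and $p'=p'(\mu)+zu'$. Then
\[
\tau_\mu(0)=-2\pi L,\qquad \tau_\mu'(0)=T\,u'\cdot A'u'-\beta(\mu)^2\partial_eT .
\]
We call $u$ \emph{admissible} if $u\cdot\omega(I_0)=0$, $\beta\ne0$, and $\tau_\mu'(0)>0$ for all $\mu\in[0,1]$. Since $n\ge3$, there is a unit vector $u'\perp\omega'(I_0)$. For large $L$ the vector $(L,u')$ is then admissible and its direction lies in $O$. If $A$ is positive definite, every $u\perp\omega(I_0)$ with $k\cdot Au\ne0$ is admissible.

For $J\in R_k$ near $I_0$ put $I=J+rp$ and $\epsilon=\mu r^2$. After a change of time the Hamiltonian becomes
\begin{equation}\label{scaled}
\tilde H=\omega_*\cdot p+h_r(p)+\mu f(J+rp,\theta;\mu r^2),\qquad\omega_*=\omega(J)/r,
\end{equation}
where $h_r(p)=(h(J+rp)-h(J)-r\omega(J)\cdot p)/r^2=\frac12p\cdot\D^2h(J)p+O(r)$.

The choices below are made in the following order. We first fix $\sigma$ such that $f$ is holomorphic for $I$ near $I_0$ and $|\Im\theta|<2\sigma$; for Theorem~\ref{thm:1} this set is also to lie in $\mathscr W$. We apply Lemma~\ref{lem:inst} with a sufficiently small strip and fix an admissible $u$. We then fix a bounded domain $\B=\{|p|<R,\ |\Im\theta|<\sigma\}$ containing all the model tori used below, and the neighborhoods of those tori. After that we choose, in turn, $\gamma$, $\delta$, a neighborhood of $I_0$, the vectors $l$, the number $\mu$, and $\epsilon_0$. The constants $c,C>0$ do not depend on $\gamma$ or on later choices. The constants implied in $O(r^j)$ may depend on everything except $r$.

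\subsection{Real tori along the resonance}

Truncate the Fourier series of $f(J,\theta;0)$ with an error much smaller than $\delta$. By \eqref{base}, the remaining modes outside $\Z k$ are uniformly nonresonant for $J$ in a small connected neighborhood $R_k^0$ of $I_0$ in $R_k$. A shift $p\mapsto p+r\D\chi(\theta)$ removes them. For $J\in R_k^0$, $\mu$ close to $1$ and $r$ small we obtain
\[
\tilde H=\omega_*\cdot p+K_1+P,\qquad|P|\le\delta\ \text{ on }\B.
\]
Introduce action-angle variables $(\xi,\phi)$ of $K_1$ near the torus $\{e=e_0,\ p'=0,\ y>0\}$, with $\theta-\phi$ periodic and $\xi'=p'$. We are in case (a), because $\partial_eT\ne0$ and $\det A'\neq0$. Use $v=\D N(\xi)$ as the parameter, let $v_0$ correspond to this torus, and take $\Xi=\{|v-v_0|<5\rho_0\}$ with $\rho_0$ small.

Let $\A_J$ be the family of real tori with real parameters in $\Xi_{2\gamma}\cap\{|v-v_0|\le\rho_0\}$. It fills a fixed neighborhood $\N=\{|e-e_0|+|p'|<\eta_0,\ y>0\}$ up to measure $C\gamma$.

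Let $F$ be a real-valued analytic first integral. It is constant on each torus of $\A_J$, so $X_F$ is tangent to the torus. Since $X_F$ commutes with the flow, it is a constant field $\nu\cdot\partial_\phi$ there. For $l\in\Z^n$ put
\[
\mathscr D_l=(k\cdot\omega_\xi)(l\cdot\nu)-(l\cdot\omega_\xi)(k\cdot\nu).
\]
Note that $k\cdot\omega_\xi\ne0$.

\begin{lem}\label{lem:cont}
Let $F$ be holomorphic on $\mathscr W$. Suppose that, for one $J\in R_k^0$, $\mathscr D_l$ vanishes on a subfamily of $\A_J$ of positive measure. Then it vanishes on all of $\A_J$ for every $J\in R^0_k$.
\end{lem}

\begin{proof}
The vector $\nu$ is the mean of $\partial_pF\circ X_\xi$. This formula extends $\mathscr D_l$ to a continuous function on $\Xi_\gamma$ that is holomorphic along holomorphic curves.

Let $v_1$ be the parameter of any torus of $\A_J$. By Fubini's theorem in polar coordinates, some real line $v_1+tb$, $|b|=1$, meets the given zero set in positive length. Let $Z\subset[-2\rho_0,2\rho_0]$ be the compact set of $t$ for which $v_1+tb$ is a parameter of $\A_J$. It contains $0$.

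Each divisor $m\cdot(\omega_*+v_1+tb)$ is a real affine function of $t$. Hence, for $t_0\in Z$ and $\Im t\ge|\Re t-t_0|$, its modulus at $t$ is at least $1/\sqrt2$ times its modulus at $t_0$. Consequently the closure of
\[
\{t\mid |\Re t|<2\rho_0,\ \operatorname{dist}(\Re t,Z)<\Im t<3\rho_0\}
\]
is mapped into $\Xi_\gamma$. This is a Jordan domain whose boundary is rectifiable and contains $Z$. By the Riesz--Privalov theorem \cite{Koo}, a function that is holomorphic in such a domain, continuous on its closure and zero on a boundary set of positive length vanishes identically. Thus $\mathscr D_l(v_1)=0$.

If $|J-\tilde J|\le cr$, the regions $\N$ attached to $J$ and $\tilde J$ overlap in scaled measure at least $c$. Two minimal tori that meet coincide. For small $\gamma$ the families $\A_J$ and $\A_{\tilde J}$ therefore share a subfamily of positive measure. Finitely many such steps connect any two points of $R_k^0$.
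\end{proof}

\subsection{An oblique crossing of two resonances}

Let $l=(l_1,l')\in\K$ with $l/|l'|$ very close to $u$. Write $l'=d\,l_0'$ with $l_0'$ primitive and $d\ge1$, and put
\[
\Lambda=\Z k\oplus\Z(0,l_0'),\qquad x=l'\cdot\theta'/|l'|\ \bmod\ 2\pi/|l_0'|.
\]
By \eqref{base} the direction $u'$ is not rational. Hence $|l_0'|$ is as large as we please, and $R_k\cap R_l$ passes as close to $I_0$ as we please.

For $J\in R_k\cap R_l$ near $I_0$, the conditions
\[
h_r(p)=E(0),\qquad p'\in p'(0)+\R l',\qquad l\cdot\D h_r(p)=0
\]
define an analytic function $p(r;J)$ near the model solution, because $\tau_0'(0)\neq0$. The point $I(r;J)=J+rp(r;J)$ lies in $R_l$. Since $y>0$, the vector $\partial_rI(0;J)$ is transverse to $R_k$. These points therefore fill an open subset of the connected manifold $R_l$. As $l$ is active, for almost every $J$ there are $j\ne0$ and $M\geq1$ such that
\begin{equation}\label{order}
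\hat f_{jl}(I(r;J))\ne O(r^M).
\end{equation}
We fix such a $J$ that also satisfies $|m\cdot\omega(J)|\ge c_J|m|^{-n}$ for all $m\notin\Lambda$. This is possible because $\dim(R_k\cap R_l)=n-2\ge1$.

We now average out the modes outside $\Lambda$. If they contribute $r^jG$ to \eqref{scaled}, the Lie transform with generator $r^{j+1}(\omega(J)\cdot\partial_\theta)^{-1}G$ reduces them to $O(r^{j+1})$. After $M$ steps we have real symplectic coordinates, $O(r)$-close to the old ones, in which
\begin{equation}\label{nf}
\tilde H=\omega_*\cdot p+K(p,q,x;r,\mu)+O(r^M)\quad\text{on }\B.
\end{equation}
The function $K$ is analytic near $r=0$, $\mu\in[0,1]$. The generators are $O(\mu)$ and, to first order in $\mu$, have no modes in $\Lambda$. Hence
\begin{equation}\label{first}
K=h_r(p)+\mu\sum_{m\in\Lambda}\hat f_m(J+rp)e^{im\cdot\theta}+O(\mu^2).
\end{equation}
Since $|l_0'|$ is large and $J$ is close to $I_0$, we have $|K-K_\mu|\le\delta/2$ for small $r$. The term $\omega_*\cdot p$ does not affect the variables $(p,q,x)$.

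Let $\P$ be the return map of $K$ to the section $S=\{q=q_0\}$, in the variables $(p,x)$. It preserves $K$ and the class of $p'$ modulo $\R l'$. On the annulus
\[
\mathbb A=\{K=E(\mu),\ p'=p'(\mu)+zl'/|l'|,\ |z|<z_0\},
\]
where $z_0$ is small and fixed, it is an exact area-preserving map. It is $C^1$-close to $(x,z)\mapsto(x+\tau_\mu(z),z)$, uniformly in $l$ and $\mu\in[0,1]$.

For $\mu$ close to $1$ we use the variables of Lemma~\ref{lem:inst} together with $\xi'=p'$ and $\phi'=\theta'-\alpha q$. In them $K_1=N_1(\xi_1)+\frac12\xi'\cdot A'\xi'$. Apply case (b) of Proposition~\ref{prop:KAM} with $P=K-K_1$ and $\Xi=\Xi_1\times\{|\xi'-p'(1)|<\rho_1\}$, where $\rho_1$ is small and fixed. The number $l'\cdot A'\xi'/|l'|$ is close to the nonzero real number $\beta(1)$, and $\overline{\mathbb D}\cap\R=\emptyset$. Hence $|m\cdot\omega|\ge c|m|$ for $m\in\Lambda$ and $\omega\in\Omega(\xi)$, so that $\Xi_\gamma^\Lambda=\Xi$. This is where the obliqueness $\beta\neq0$ enters.

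Let $\xi\in i\R\times\R^{n-1}$ be near $(\xi_1^0,p'(1))$. The real points of $X_\xi$ are those with $\phi_1\in i\R$ and $\phi'$ real. They cut $S$ transversally in a graph
\[
\Gamma_\xi=\{p=G(x,\xi;r,\mu)\},
\]
with $G$ analytic. By (i), these graphs foliate a fixed neighborhood $S_0$ of $\{y=y_0,\ p'=p'(1)\}$ in $S$. The first integrals $K$ and $p'$ modulo $\R l'$ are constant on each $X_\xi$, so every leaf that meets $\mathbb A$ lies in it. Let $\Psi(p,x)$ be the label $\xi$ of the leaf through $(p,x)$, and put
\[
\Delta(x,\xi;r,\mu)=\Psi\bigl(\P(G(x,\xi;r,\mu),x)\bigr)-\xi .
\]
This function measures the failure of the real dynamics to preserve the leaves.

\begin{lem}\label{lem:defect}
The relation $\partial_x\Delta=O(r^M)$ does not hold identically in $(x,\xi,\mu)$.
\end{lem}

\begin{proof}
On $\mathbb A$ write
\[
\P^d(x,z)=(x-2\pi l_1/|l_0'|+\Theta,\ z+\Pi).
\]
A \emph{resonant circle} is a continuous graph $z=g(x)$, invariant under $\P$ at $r=0$, on which $\Theta=\Pi=0$.

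\emph{Step 1: properties of resonant circles.} Both $\P$ and $\P^{-1}$ preserve the order of the points of such a graph. By the twist condition, $g$ has a Lipschitz constant at most $C$. The mean advance of $x$ is $-2\pi l_1/|l'|$, which is close to $\tau_\mu(0)$, so $g$ is small somewhere. Its period $2\pi/|l_0'|$ is small, so $|g|<z_0/2$ everywhere.

Let $\psi$ be the bi-Lipschitz circle map induced on the graph. Let $x_j(t)$ be the $x$-coordinate of $\P^j(x,g(x)+t)$ for small $t>0$. These points stay above the graph. By the twist condition, $x_1(t)\ge\psi(x)+ct$ and $x_{j+1}(t)\ge\psi(x_j(t))$. Hence $\partial_z\Theta>0$ on the graph.

Near a resonant circle with parameter $\mu$, the equation $\Theta=0$ thus has a unique solution $z=g(x;r,\tilde\mu)$, analytic for $(r,\tilde\mu)$ near $(0,\mu)$. Let $\mathscr M(x;r,\tilde\mu)$ be the value of $\Pi$ on it.

\emph{Step 2: continuation in $\mu$.} Let $\mathscr G$ be the set of $\mu\in[0,1]$ having a resonant circle for which $\mathscr M=O(r^M)$ identically in $(x,\tilde\mu)$.

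The set $\mathscr G$ is open. Indeed, for $\tilde\mu$ near such a $\mu$, the graph $g(\cdot;0,\tilde\mu)$ consists of points with $\Theta=\Pi=0$. Its image under $\P$ is a nearby curve of such points, so by uniqueness the graph is invariant.

The set $\mathscr G$ is closed. If $\mu_i\in\mathscr G$ and $\mu_i\to\mu$, then by Step 1 a subsequence of the circles converges to a resonant circle for $\mu$. By uniqueness, the function $\mathscr M$ of the limit circle agrees near $\mu_i$ with that of the $i$th circle, for large $i$. Its Taylor coefficients in $r$ of order less than $M$ vanish on an open set of $\tilde\mu$, hence identically.

\emph{Step 3: $0\notin\mathscr G$.} At $\mu=0$ the momenta are conserved, and the curve $\Theta=0$ is $p=p(r;J)$. It consists of closed orbits of $K$ in the variables $(q,x)$, with some period $T_r$. Integrate $\dot z=-\partial_xK$ along them and use \eqref{first}. Only the multiples of $l$ contribute, so
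\[
\partial_\mu\mathscr M\big|_{\mu=0}=-T_r|l'|\sum_{j\in\Z} ij\,\hat f_{jl}(I(r;J))\,e^{ij(l_1q_0+|l'|x)}.
\]
By \eqref{order} this is not $O(r^M)$. By Step 2, $\mathscr G$ is empty.

\emph{Step 4.} Suppose that $\partial_x\Delta=O(r^M)$ identically. By exactness each leaf meets its image, so $\Delta$ has a zero on each leaf. Thus $\Delta=O(r^M)$.

At $r=0$, $\mu=1$ the leaves in $\mathbb A$ are then invariant. Since $\P$ preserves area, it preserves a smooth measure on each leaf and is conjugate to a rotation there. By the twist condition and the intermediate value theorem, one leaf is a resonant circle.

For nearby $(r,\tilde\mu)$, on the curve $\Theta=0$, the map $\P^d$ restores $x$ and changes $\Psi$ by $O(r^M)$. Hence $\Pi=O(r^M)$ there. This gives $1\in\mathscr G$, a contradiction.
\end{proof}

Write $\Delta=\sum_jr^j\Delta_j$, and let $j_0<M$ be the least index with $\partial_x\Delta_{j_0}\not\equiv0$. For all $\mu$ near $1$ outside a discrete set, $\Delta_{j_0}(\cdot,\xi;\mu)$ is nonconstant for almost every $\xi$. We fix such a $\mu$. Then, for every constant $C_1$,
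\begin{equation}\label{osc}
\operatorname{meas}\{\xi\mid\operatorname{osc}_x\Delta(\cdot,\xi;r,\mu)\le C_1r^M\}\to0\quad\text{as }r\to0.
\end{equation}

We next apply case (b) to the full Hamiltonian \eqref{nf}, with $\Lambda=\Z^n$. For $\xi\in\Xi_\gamma$ as above, we obtain tori $\tilde X_\xi$ whose real points cut $S$ in graphs $\tilde\Gamma_\xi$ over $\T^{n-1}$. These graphs fill $S_0$ up to measure $C\gamma$.

Multiply the remainder in \eqref{nf} by a complex parameter of modulus up to $c_lr^{-M}$, with $c_l$ so small that the product is at most $\delta$. Parts (i) and (ii) of Proposition~\ref{prop:KAM} and the Schwarz lemma then give
\begin{equation}\label{close}
\Psi=\xi+O(r^M)\quad\text{on }\tilde\Gamma_\xi .
\end{equation}

\begin{prop}\label{prop:cross}
For every small $\epsilon>0$ there are $\tilde J\in R_k^0$ and a subfamily of $\A_{\tilde J}$ of positive measure with the following property. On this subfamily $\mathscr D_l=0$ for every real-valued analytic first integral $F$ that is constant on each graph $\tilde\Gamma_\xi$.
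\end{prop}

\begin{proof}
Let $\tilde\P$ be the return map of \eqref{nf}. It preserves the measure $\partial_{p_1}\tilde H\,dp\,d\theta'$ and changes $p$ by $O(\delta)$. By Gronwall's inequality it agrees with $\P$ in the variables $(p,x)$ up to $O(r^M)$.

The flow-out of $\tilde\Gamma_\xi$ is Lagrangian and $F$ is constant on it, so $X_F$ is tangent to it. Hence the vector field
\[
Y=X_F-\frac{\partial_{p_1}F}{\partial_{p_1}\tilde H}X_{\tilde H}
\]
on $S$ is tangent to the compact graphs $\tilde\Gamma_\xi$, and is complete on them. It is invariant under $\tilde\P$, because $X_F$ commutes with $X_{\tilde H}$.

Consider a point of $\tilde\Gamma_\xi$ whose image lies on some $\tilde\Gamma_{\tilde\xi}$. Its whole $Y$-orbit lies in $\tilde\Gamma_\xi\cap\tilde\P^{-1}\tilde\Gamma_{\tilde\xi}$. By \eqref{close},
\[
\Delta(x,\xi)=\tilde\xi-\xi+O(r^M)
\]
along this orbit, with a constant independent of $F$. If the lift of $x$ is unbounded on the orbit, then $x$ takes all values, so $\xi$ belongs to the set in \eqref{osc}. Therefore $x$ is bounded along the $Y$-orbits of all points of a set $Z$ that does not depend on $F$. This set fills a fixed smaller neighborhood $S_1\subset S_0$ up to measure $C\gamma+o(1)$.

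Let $\tilde J\in R_k$ be the point with $\tilde J'=J'+rp'(1)$. The tangent space of $R_k$ at $I_0$ is $dI_1=-\alpha\cdot dI'$. Recentering at $\tilde J$ therefore subtracts $p'(1)$ from $p'$ and changes $y$ only slightly. If $S_1$ was chosen small, the flow-out of $Z$ over one turn lies in the region $\N$ attached to $\tilde J$. It has measure at least $c$. For small $\gamma$, a subfamily of $\A_{\tilde J}$ of positive measure thus meets $Z$.

On a torus of this subfamily, the $Y$-orbit of a point of $Z$ has the form $\phi(0)+t\nu+g(t)\omega_\xi$, $t\in\R$, for some real function $g$. Along it both $k\cdot\theta=q$ and $l\cdot\theta=l_1q+|l'|x$ are bounded, and so is $\theta-\phi$. Eliminating $g(t)$, we find that $t\mathscr D_l$ is bounded. Hence $\mathscr D_l=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:1}}

By taking real and imaginary parts we may assume that $F$ is real on $U\times\T^n$. Since $u/|u|\in O$, assumption (A2) provides $l^{(1)},\dots,l^{(n-1)}\in\K$, with directions as close to that of $u$ as required, which together with $k$ span $\R^n$. We choose one $\mu$ that is suitable for all of them. Every small $\epsilon>0$ has the form $\mu r^2$.

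For small $r$ the complex tori $\tilde X_\xi$ lie in $\mathscr W$. The function $F\circ\tilde X_\xi$ is annihilated by $\omega_\xi\cdot\partial_\phi$, and $m\cdot\omega_\xi\ne0$ for $m\ne0$. So it is constant, and Proposition~\ref{prop:cross} applies to $F$.

By Lemma~\ref{lem:cont}, all the $\mathscr D_{l^{(j)}}$ vanish on every torus of $\A_{I_0}$. On such a torus the vector $(k\cdot\omega_\xi)\nu-(k\cdot\nu)\omega_\xi$ is orthogonal to $k$ and to each $l^{(j)}$, so it is zero. Thus $X_F$ is parallel to $X_{H_\epsilon}$ on a set of positive measure. By analyticity, $dF\wedge dH_\epsilon\equiv0$. The threshold $\epsilon_0$ did not depend on $F$. \qed

\subsection{Proof of Theorem~\ref{thm:2}}

We now use the variables \eqref{moser} and a single vector $l$. The tori $\tilde X_\xi$ need not lie in the domain of a real-analytic integral, and the next lemma overcomes this.

\begin{lem}\label{lem:real}
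If $w_0$ was chosen small enough, every real-analytic first integral $F$ is constant on each $\tilde\Gamma_\xi$.
\end{lem}

\begin{proof}
Let $\xi=(i\zeta,\xi')\in\Xi_\gamma$. This condition restricts only $\xi'$, which we fix. At the real points of the torus, $F\circ\tilde X_\xi$ is real-analytic in $\zeta$. It therefore suffices to prove that it is constant there for all sufficiently small $\zeta\ne0$.

Parametrize the torus by $z=e^{i\phi_1}$ and real $\phi'$. The flow is generated by $\mathscr L=\lambda z\partial_z+\omega_\xi'\cdot\partial_{\phi'}$, where $\lambda$ is real and $\lambda=e'(\zeta)+O(\gamma)$. The components of the torus are $w_\pm$, $p'$ and $\vartheta=\theta'-\alpha q$. Extend them by the backward flow to an annulus $\varrho\le|z|\le1$, as long as
\begin{equation}\label{boot}
|w_\pm|,\ |p'-\xi'|,\ |\vartheta-\phi'|\le2w_0 .
\end{equation}
For small $\zeta$ this holds with $\varrho=1/2$. We claim that the extension reaches $\varrho=2|\zeta|/w_0^2$.

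Since $\gamma$ and $\delta$ are chosen after $w_0$, the equations of motion and \eqref{boot} give
\[
(\mathscr L\mp\lambda)w_\pm=O(w_0^3),\quad\mathscr Lp'=O(w_0^3),\quad\mathscr L(\vartheta-\phi')=A'(p'-\xi')+O(w_0^3),
\]
with constants independent of $w_0$ and $\varrho$. Suppose that $(\mathscr L-j\lambda)g=b$ on the annulus. For $i\ne j$, the Laurent coefficients satisfy
\[
g_i(\phi')=\pm\int_0^\infty e^{-\lambda|i-j|t}\,b_i(\phi'\mp\omega_\xi't)\,dt .
\]
The Cauchy--Schwarz and Parseval inequalities on each circle $|z|=\mathrm{const}$ yield
\[
|g-g_jz^j|\le2\sup|b|\int_0^\infty(e^{2\lambda t}-1)^{-1/2}dt=\frac{\pi}{\lambda}\sup|b|.
\]
Reading off the coefficients $g_j$ at $|z|=1$, we find that $w_+-w_0z$, $p'-\xi'$, $\vartheta-\phi'$ and $w_--\kappa(\phi')/z$ are all $O(w_0^3)$. Here $\kappa$ is the coefficient of $1/z$ in $w_-$.

The $i$th Laurent coefficient of each of these four functions is $O(w_0^3)$ for $i\ge0$ and $O(w_0^3\varrho^{|i|})$ for $i<0$. By Proposition~\ref{prop:KAM}(iv), for $\varrho\le1/2$,
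\[
\zeta=\frac1{2\pi i}\oint(w_-\,dw_++p'\cdot d\vartheta)=(w_0+O(w_0^3))\kappa+O(w_0^6\varrho).
\]
So $|\kappa|/\varrho\le w_0$ as long as $\varrho\ge2|\zeta|/w_0^2$. The inequalities \eqref{boot} then remain strict, which proves the claim.

On the circle $|z|=\sqrt\varrho$, each component differs from its zeroth Laurent coefficient by $O(\sqrt\varrho)$. That coefficient is real by Proposition~\ref{prop:KAM}(iii). For small $\zeta$, this part of the torus therefore lies in the complex neighborhood on which $F$ is holomorphic. There $\mathscr L(F\circ\tilde X_\xi)=0$, so $F\circ\tilde X_\xi$ is constant. The real flow carries the real points $z=\sqrt\varrho$ to the real points near $z=1$, and the lemma follows.
\end{proof}

By Lemma~\ref{lem:real} and Proposition~\ref{prop:cross}, there is a family of real tori of positive measure on which the vector $\nu$ of every real-analytic first integral satisfies $\mathscr D_l=0$. This is a nontrivial linear equation for $\nu\in\R^n$. Any $n$ first integrals are thus dependent on a set of positive measure, and hence everywhere.

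Finally, let $Y$ be an analytic vector field commuting with $X_{H_\epsilon}$. In the coordinates of Proposition~\ref{prop:KAM}(iv), its components on a torus of $\A_{I_0}$ satisfy
\[
\omega_\xi\cdot\partial_\phi Y^\eta=0,\qquad\omega_\xi\cdot\partial_\phi Y^\phi=C(\phi)Y^\eta .
\]
The first equation makes $Y^\eta$ constant, and the mean of the second gives $Y^\eta=0$. So $Y$ is tangent to these tori, and at most $n$ such fields can be independent. Integrability would then require at least $n$ independent first integrals, which we have excluded. \qed

\begin{rmk}\label{rmk:gen}
Assumption (A2) served only to find $k$, $I_0$ and the vectors $l$. Suppose instead that $k\in\K$ and $I_0\in R_k$ satisfy \eqref{base}, and that we are given finitely many admissible directions. Suppose that every neighborhood of this finite set contains directions of active vectors which, together with $k$, span $\R^n$. Choosing the constants for all these directions at once, we obtain Theorem~\ref{thm:1}. We also obtain Theorem~\ref{thm:2} if the extrema of $V_k(I_0,\cdot)$ are nondegenerate.
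\end{rmk}

\section{Relationship with the Melnikov Method}

On an unperturbed torus filled with orbits of period $T$, the Melnikov vector of \cite{MY} for \eqref{sys} is
\[
-T\sum_{m\cdot\omega(I)=0}im\,\hat f_m(I)e^{im\cdot\theta}.
\]
Thus $k$ is active precisely when its multiples contribute to this vector on some periodic torus in $R_k$. Under (A1) and (A2), Corollary~2.3 of \cite{MY} excludes Liouville integrability with integrals that depend analytically on $\epsilon$.

For $n\ge3$, and under (A3), Theorem~\ref{thm:2} removes the dependence on $\epsilon$. It also excludes integrability with a larger number of commuting vector fields, a possibility left open in Remark~2.5(ii) of \cite{MY}. The same step cannot be taken for arbitrary non-Hamiltonian perturbations: Remark~6.2(ii) of \cite{MY} gives a system with nonzero Melnikov function that is integrable for every $\epsilon\neq0$.

\section{Examples}

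\subsection{A perturbation containing all harmonics}
Let $f=\prod_{j=1}^n(2-\cos\theta_j)^{-1}$. Then $\hat f_m=3^{-n/2}(2-\sqrt3)^{|m_1|+\dots+|m_n|}$, so each $V_k$ is a multiple of a Poisson kernel and has nondegenerate extrema. Both main theorems apply for every $n\ge3$ and every $h$ satisfying (A1).

\subsection{Coupled oscillators}
A conservative counterpart of the oscillators in Section~6.2 of \cite{MY} is
\[
H_\epsilon=\tfrac12|I|^2+\epsilon\sum_{i<j}\sum_{(k_1,k_2)}b_{k_1k_2}\cos(k_1\theta_i-k_2\theta_j),\qquad n\ge3 .
\]
The inner sum runs over coprime pairs of positive integers, and $b_{k_1k_2}$ decays exponentially. Suppose that $\{k_1/k_2\mid b_{k_1k_2}\ne0\}$ is dense in $(0,\infty)$, and let $U$ be a ball in the positive orthant.

\begin{prop}
The conclusions of Theorems~\ref{thm:1} and \ref{thm:2} hold for this system.
\end{prop}

\begin{proof}
Here (A2) fails, so we use Remark~\ref{rmk:gen}. Let $e_1,\dots,e_n$ be the standard basis. Take an active $k=k_1e_1-k_2e_2$ and a generic $I_0\in R_k$. Then $V_k$ is a cosine. For $3\le j\le n$, the vector $I_{0j}e_1-I_{01}e_j$ is orthogonal to $\omega(I_0)=I_0$ but not to $k$, so it is admissible. The active vectors near its direction span the plane of $e_1$ and $e_j$. These planes and $k$ span $\R^n$.
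\end{proof}

\subsection{Two degrees of freedom}
The following example is in the spirit of the systems linear in the actions studied by Moshchevitin \cite{Mos}.

\begin{prop}
Let $(\epsilon_i)_{i\geq1}$ be any sequence of nonzero real numbers. There is a system \eqref{sys} with $n=2$ that satisfies the hypotheses of Theorem~\ref{thm:P} and has, for each $\epsilon=\epsilon_i$, an additional first integral holomorphic on $\{I_2\ne0\}$.
\end{prop}

\begin{proof}
Let $k_j=(k_{j1},k_{j2})$, $j\ge1$, list the primitive vectors up to sign. Put
\[
H_\epsilon=\frac1{I_2}\Bigl(I_1+\epsilon\sum_jv_j(\epsilon)\cos(k_j\cdot\theta)\Bigr),\qquad v_j(\epsilon)=c_j\prod_{i\le j}\Bigl(1-\frac{\epsilon}{\epsilon_i}\Bigr),
\]
where $c_j>0$ decreases so fast that the sum is entire. The map $\omega=(1/I_2,-I_1/I_2^2)$ is a diffeomorphism of $\{I_2>0\}$ onto a half-plane. We let $U$ be the preimage of a ball. Every resonance is active, since $v_j(0)\neq0$.

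We have $\dot\theta=(1,-H_\epsilon)/I_2$. At $\epsilon=\epsilon_i$ only the terms with $j<i$ remain, and direct differentiation shows that
\[
\Bigl(I_2+\epsilon\sum_{j<i}\frac{v_jk_{j2}\cos(k_j\cdot\theta)}{k_{j1}-k_{j2}H_\epsilon}\Bigr)\prod_{j<i}(k_{j1}-k_{j2}H_\epsilon)
\]
is a first integral. It is holomorphic on $\{I_2\neq0\}$. It is independent of $H_\epsilon$, because its derivative in $I_2$ at fixed $(H_\epsilon,\theta)$ does not vanish identically.
\end{proof}

In this example $h$ is isoenergetically degenerate. Our method does not address isoenergetically nondegenerate systems with $n=2$.

\appendix
\section{Proof of Proposition~\ref{prop:KAM}}

We follow Kolmogorov's scheme \cite{Kol}, with the Fourier truncation used in \cite{Po}. Let $\eta$ be the displacement of the action from $\xi$, and let $s_0=s$, $s_{j+1}=s_j-\sigma_j$, $\sigma_j=2^{-j-3}s$. At step $j$, on $\{|\eta|<s_j,\ |\Im\phi|<s_j\}$, the Hamiltonian is
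\[
\mathrm{const}+\omega_j\cdot\eta+Q_j+R^0(\phi)+R^1(\phi)\cdot\eta,\qquad Q_j=\tfrac12\eta\cdot C_j(\phi)\eta+O(|\eta|^3),
\]
with $|R^0|,|R^1|\le\delta_j$. Initially $\omega_0=\omega_*+\D N(\xi)$ and $\delta_0=O(\delta)$.

Let $\langle\cdot\rangle$ denote the mean, and let $[\cdot]$ retain the modes with $0<|m|\le n_j$. Define $\chi=\chi^0(\phi)+\lambda\cdot\phi+\chi^1(\phi)\cdot\eta$, with $\chi^0,\chi^1$ of mean zero, by
\begin{gather*}
\omega_j\cdot\partial_\phi\chi^0=[R^0],\qquad
\langle R^1-C_j(\lambda+\D\chi^0)\rangle=\omega_{j+1}-\omega_j,\\
\omega_j\cdot\partial_\phi\chi^1=[R^1-C_j(\lambda+\D\chi^0)].
\end{gather*}
In case (a) we set $\omega_{j+1}=\omega_j$ and solve for $\lambda$. In case (b) we set $\lambda_1=0$ and $\omega_{j+1}'=\omega_j'$, and solve for $\lambda'$ and $\omega_{j+1,1}$. Both are possible while $\langle C_j\rangle$ stays close to $\D^2N(\xi)$.

The time-one map of $\chi$ is symplectic and affine in $\eta$. The bracket $\{\omega_j\cdot\eta+Q_j,\chi\}$ cancels $R^0+R^1\cdot\eta$, except for a constant, the term $(\omega_{j+1}-\omega_j)\cdot\eta$, terms of order $|\eta|^2$ and the Fourier tails. The equations for $\chi$ bound this bracket, apart from its constant term, independently of $\omega_*$. The lower bound on the divisors and Cauchy's estimates therefore show that the new affine terms are at most
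\[
C\gamma^{-4}\sigma_j^{-b}\bigl(\delta_j^2+e^{-n_j\sigma_j/4}\delta_j\bigr),
\]
where $b$ depends only on $n$.

Take $\delta_j=\delta_0^{(3/2)^j}$ and $n_j=4\sigma_j^{-1}\log(1/\delta_j)$. If $\delta_0$ is small in terms of $\gamma$, this bound is at most $\delta_{j+1}$. Moreover, the $j$th transformation, $Q_j$ and $\omega_j$ then have increments $O(\delta_j^{1/2})$. Hence $\langle C_j\rangle$ stays close to $\D^2N$, and in case (b) $\omega_{j,1}$ stays in $\mathbb D$. The composed transformations converge, and $X_\xi$ is the image of $\eta=0$. This gives the torus and (iv); the action along $\phi_1$-loops is preserved in case (b) because $\lambda_1=0$.

Step $j$ uses only divisors with $|m|\le n_j$. It is therefore defined, with the same estimates, for $\xi$ in the $h_j$-neighborhood of $\Xi_\gamma^\Lambda$, where $h_j=c\gamma n_j^{-n-1}$. It is holomorphic there in $\xi$ and in $P$. By Cauchy's estimate, the $j$th increment of $W$ has Lipschitz constant $O(\delta_j^{1/2}/h_j)$ on $\Xi_\gamma^\Lambda$. The sum of these constants tends to $0$ with $\delta_0$. Together with uniform convergence this proves (i).

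Every step preserves the spectrum in $\Lambda$, involves $\omega_*$ only through the divisors, and respects the symmetry $\iota$. This proves (ii) and (iii). \qed

\end{document}
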